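\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\calclayout
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\1}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Localization for disordered spin systems]{Exponential localization of the excitations of disordered quantum spin systems via Agmon estimates in physical space}
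\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider quantum spins on $\Z^d$ in a random magnetic field whose strength is bounded away from zero, coupled by an arbitrary weak short range interaction. No conservation law or sign condition is assumed, and the ground state is not explicit. In every dimension and every fixed energy window above the ground state, we prove that for weak coupling the Hamiltonian of the infinite system has pure point spectrum almost surely. Its eigenstates are exponentially localized perturbations of the ground state, and a local excitation stays localized for all times. For chains whose couplings are random and can be close to zero, for example uniformly distributed, one coupling threshold works for all energies, so that the whole spectrum is pure point. The results concern finite excitation energy, not positive energy density.
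\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

Disorder can stop a quantum particle from moving. This was predicted by Anderson \cite{An}, and for one particle on $\Z^d$ at strong disorder it is a theorem: the spectrum is pure point and the eigenfunctions decay exponentially \cite{FS,DK,AM}. It is much harder to decide whether the same holds for the excitations of an interacting system with infinitely many degrees of freedom. That question was studied by Fleishman and Anderson \cite{FA} and has grown into the subject of many-body localization \cite{BAA}.

The localization landscape of Filoche and Mayboroda \cite{FM} gives a deterministic approach to the one-particle problem. One bounds the Hamiltonian from below by an effective potential and then applies Agmon's method \cite{Ag,ADFJM}. Wang and Zhang \cite{WZ} developed this approach for tight-binding Hamiltonians, and Balasubramanian, Liao and Galitski \cite{BLG} did so for interacting systems on the graph of Fock states. Wang and Zhang observe that decay on this graph has not led to decay on the lattice that carries the spins, and they name spin chains in physical space as their eventual goal. In this paper we prove localization in physical space for the finite energy excitations of a general class of spin systems.

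Earlier results of this kind rely on a special structure. The XY chain reduces to free fermions \cite{HSS}. The multi-particle Anderson model has a fixed number of particles \cite{AW,CS,KN}, and the Holstein model of \cite{MS} has one particle coupled to local oscillators. The closest work concerns the random ferromagnetic XXZ chain, which conserves the number of down spins and has a product ground state. After results in the droplet spectrum \cite{BW,EKS}, Elgart and Klein proved localization and slow propagation for this chain in any fixed energy window, in a parameter regime that depends on the window \cite{EK1,EK2,EK3}. For strongly disordered chains without a restriction on the energy, Imbrie \cite{Im} derived many-body localization from an unproved assumption on level spacings, and De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{DGHP} proved the absence of normal heat conduction.

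We now describe the model. Each site of $\Z^d$ carries a spin $\frac12$ with Pauli matrices $\boldsymbol\sigma_x$. We write $\fA_X$ for the algebra of observables supported in $X$, and $\fA=\fA_{\Z^d}$ for the quasi-local algebra. Distances are taken in the sup norm, and $Q_R(x)$ is the cube of radius $R$ about $x$. A bond $b$ is a pair of nearest neighbors, and connectedness refers to bonds. For finite $\Lambda$, let
\begin{equation}\label{eq:H}
H_\Lambda=\frac12\sum_{x\in\Lambda}\mathbf h_x\cdot\boldsymbol\sigma_x+\gamma\sum_{X\subset\Lambda}J_XV_X,\qquad J_X=\prod_{b\subset X}J_b .
\end{equation}
Here $X$ runs over the nonempty finite connected sets, and the $V_X\in\fA_X$ are any deterministic self-adjoint operators with $\sup_x\sum_{X\ni x}e^{6|X|}\|V_X\|\le1$. The couplings $J_b\in[-1,1]$ are i.i.d. They may all equal $1$, so every bounded finite range interaction is allowed after rescaling $\gamma$.

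The fields $\mathbf h_x\in\R^3$ are i.i.d.\ and independent of the couplings. We put $h_x=|\mathbf h_x|$ and $\theta_x=\mathbf h_x/h_x$, and assume that
\begin{equation}\label{eq:field}
1\le h_x\le M,\qquad \big|\PP\{(h_x+t,\theta_x)\in\mathcal B\}-\PP\{(h_x,\theta_x)\in\mathcal B\}\big|\le C_0|t|
\end{equation}
for all real $t$ and all Borel sets $\mathcal B$. One example is $\mathbf h_x=(0,0,v_x)$, where $v_x$ has a density of bounded variation supported in $\{1\le|v|\le M\}$. Another is the uniform law on $[1,2]\times\{0\}\times[-1,1]$.

There is an absolute constant $\gamma_0>0$ such that, for $|\gamma|\le\gamma_0$, the ground states of $H_\Lambda$ converge to a state $\omega$ on $\fA$. This is known \cite{Ya,DS} and is reproved below. Let $\Omega$ be the cyclic vector of the GNS representation of $\omega$. The Hamiltonian of the infinite system is the self-adjoint operator $H\ge0$ that implements the dynamics in this representation and satisfies $H\Omega=0$. We call a vector $\psi$ with $\|\psi\|\le1$ \emph{$\delta$-localized} in a cube $Q$ if
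\begin{align*}
&\|\psi-A\Omega\|\le\delta&&\text{for some }A\in\fA_Q\text{ with }\|A\|\le1,\\
&\big|\ip\psi{B\psi}-\|\psi\|^2\omega(B)\big|\le\delta\|B\|&&\text{for all }B\in\fA_{\Z^d\setminus Q}.
\end{align*}
Up to an error $\delta$, such a vector can be created inside $Q$ and looks like the ground state outside $Q$. Our first result holds in every dimension.

\begin{theorem}[Theorems \ref{thm:green} and \ref{thm:loc}]\label{thm:main}
Let $d\ge1$ and $E>0$. There are positive constants $\gamma_E,\mu,\zeta,C$, depending only on $d,E,M,C_0$, such that the following holds for $|\gamma|\le\gamma_E$.
\begin{enumerate}
\item[(i)] Almost surely, the range of $\1_{[0,E]}(H)$ has an orthonormal basis of eigenvectors $\psi$, each of which is $C_\psi e^{-\mu R}$-localized in $Q_R(0)$ for all $R\in\N$, with $C_\psi<\infty$.
\item[(ii)] Let $x\in\Z^d$ and $R\in\N$. Outside an event of probability at most $Ce^{-R^\zeta}$, the vector $f(H)A\Omega$ is $Ce^{-\mu R}$-localized in $Q_{8R}(x)$, simultaneously for all $A\in\fA_{Q_R(x)}$ with $\|A\|\le1$ and all Borel functions with $|f|\le\1_{[0,E]}$.
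\end{enumerate}
\end{theorem}

\begin{remark}
The choice $f(\lambda)=e^{-it\lambda}\1_{[0,E]}(\lambda)$ gives a bound that is uniform in time. The constants do not depend on $V$. Setting $V_X=0$ for $X\not\subset\Lambda$ therefore gives (ii) for the excitations of $H_\Lambda$, uniformly in $\Lambda$. Since $-H_\Lambda$ is again of the form \eqref{eq:H}, there is also a dual statement at the top of the spectrum, as there is in \cite{WZ}.
\end{remark}

As in \cite{EK1,EK2,EK3}, the threshold in Theorem \ref{thm:main} depends on the energy. The second result removes this dependence in one dimension, provided weak bonds occur. We assume that, for some $\beta>0$,
\begin{equation}\label{eq:weak}
\PP\{|J_b|\le\tau\}\ge\tau^\beta\qquad\text{for all sufficiently small }\tau>0 .
\end{equation}
The uniform laws on $[0,1]$ and $[-1,1]$ satisfy \eqref{eq:weak}. No coupling has to vanish.

\begin{theorem}[Theorems \ref{thm:chain} and \ref{thm:loc}]\label{thm:main2}
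Let $d=1$ and $|\gamma|\le\gamma_0$, and assume \eqref{eq:weak}. Then (i) and (ii) hold for every $E>0$, with $\mu,\zeta,C$ depending on $E,M,C_0$ and the law of $J_b$. In particular, almost surely $H$ has pure point spectrum, and for every unitary $A\in\fA$,
\begin{equation}\label{eq:nospread}
\lim_{R\to\infty}\ \sup_{t\in\R}\ \sup_{\substack{B\in\fA_{\Z\setminus[-R,R]}\\ \|B\|\le1}}\big|\ip{e^{-itH}A\Omega}{Be^{-itH}A\Omega}-\omega(B)\big|=0 .
\end{equation}
\end{theorem}

There is no energy cutoff in \eqref{eq:nospread}, and $\gamma_0$ does not depend on the strength of the disorder. The theorem applies, for instance, to Heisenberg and XYZ chains with random bonds in a random field satisfying \eqref{eq:field}, and to the Ising chain with random bonds and random transverse and longitudinal fields.

\begin{remark}
We do not prove many-body localization at positive energy density, and the lower bound on $h_x$, which opens a gap above the ground state, is essential to our proof. Our theorems also do not contain those of Elgart and Klein. Their fields can be arbitrarily small, their Ising coupling need not be weak, and the light cone bound of \cite{EK3} is uniform over all states in the energy window.
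\end{remark}

The proof starts from a change of basis that turns the ground state into the empty configuration. This construction is due to De Roeck and Sch\"utz \cite{DS}. We repeat it because we need to know how each term depends on the disorder. In the new basis the Hamiltonian dominates an effective potential on $\Z^d$. This potential plays the part of $1/u$ in \cite{WZ}, although it does not come from a landscape equation. The resulting Agmon estimate controls all configurations with many excitations, and so replaces the conservation of particle number.

The remaining configurations are treated by multiscale analysis \cite{FS,DK}. The Hausdorff distance and the separate treatment of configurations that split into distant groups come from the multi-particle theory \cite{AW,CS,KN}, and the induction on energy comes from \cite{EK1}. In one dimension we restart this induction at each energy without decreasing $\gamma$. Localization at lower energies forces the excitations to travel together, and weak bonds then stop the group. Weak bonds were used in one-particle problems in the spirit of \cite{SS}, but cutting a bond is not a trace class perturbation here. We use instead a bound on the Green's function that has no volume factor.

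Section \ref{sec:loc} contains the change of basis, the Agmon and Wegner estimates, the multiscale analysis and the proof of Theorem \ref{thm:main}. Theorem \ref{thm:main2} is proved in Section \ref{sec:chain}.

\section{Exponential localization in a fixed energy window}\label{sec:loc}

\subsection{Preliminaries}\label{sec:pre}
Let $n_x=\frac12(1+\theta_x\cdot\boldsymbol\sigma_x)$, and choose an eigenbasis of $n_x$ measurably in $\theta_x$. The product basis vectors $\delta_S$ are labelled by the set $S$ of sites where $n_x=1$. Up to a constant, the first sum in \eqref{eq:H} is $H_0=\sum_xh_xn_x$. Let $q_X=1-\prod_{x\in X}(1-n_x)$ be the projection onto the configurations that meet $X$.

An \emph{interaction} $\Psi$ is a family of matrices $\Psi_X=(\Psi_X(S,T))_{S,T\subset X}$, indexed by the nonempty finite connected sets $X$. The entries of $\Psi_X$ are Borel functions of $(h_x,\theta_x)_{x\in X}$ and $(J_b)_{b\subset X}$, holomorphic in the $h_x$ on
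\[
\mathcal D=\{z\in\C:\dist(z,[1,M])<1/2\}.
\]
Adjoints are taken for real $h$ and extended holomorphically.

Put $j_X=\min_{b\subset X}|J_b|$ if $d=1$ and $|X|\ge2$, and $j_X=1$ otherwise. For an entry $u$ of $\Psi_X$, let $[u]$ be the least constant such that $|u|\le[u]j_X$ for all values of the parameters. Let $|\Psi_X|$ be the largest row or column sum of the matrix $([\Psi_X(S,T)])$. By Schur's test, $\|\Psi_X\|\le j_X|\Psi_X|$. We set
\[
\|\Psi\|_\kappa=\sup_x\sum_{X\ni x}e^{\kappa|X|}|\Psi_X|,\qquad \|\Psi\|'_\kappa=\sup_x\sum_{X\ni x}|X|e^{\kappa|X|}|\Psi_X| .
\]

The commutator of two interactions is given by $[A,B]_Z=\sum[A_X,B_Y]$, summed over $X\cup Y=Z$ with $X\cap Y\ne\emptyset$. For such sets $j_Xj_Y\le j_Z$, so $|A_XB_Y|\le|A_X||B_Y|$. Separating the cases $x\in X$ and $x\in Y$, we get for $0<\delta\le\kappa$
\[
\|[A,B]\|_{\kappa-\delta}\le2\|A\|'_{\kappa-\delta}\|B\|_{\kappa}+2\|A\|_{\kappa}\|B\|'_{\kappa-\delta}\le\frac4{e\delta}\|A\|_\kappa\|B\|_\kappa .
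\]
Applying this $n$ times with $\delta/n$ in place of $\delta$ gives
\begin{equation}\label{eq:ad}
\frac1{n!}\|\ad_A^nB\|_{\kappa-\delta}\le\big(4\|A\|_\kappa/\delta\big)^n\|B\|_\kappa .
\end{equation}

\begin{theorem}[Normal form, cf.\ \cite{DS}]\label{thm:nf}
There is an absolute constant $\gamma_0>0$ with the following property. For $|\gamma|\le\gamma_0$ there are a self-adjoint interaction $\Phi$ with
\[
\Phi_X=q_X\Phi_Xq_X,\qquad\varepsilon:=\|\Phi\|_4\le C|\gamma|\le1/8,
\]
and unitaries $U_\Lambda\in\fA_\Lambda$ such that
\begin{equation}\label{eq:nf}
U_\Lambda^*H_\Lambda U_\Lambda=\mathrm{const}+\sum_{x\in\Lambda}h_xn_x+\sum_{X\subset\Lambda}\Phi_X .
\end{equation}
The limit $\alpha(B)=\lim_{\Lambda\uparrow\Z^d}U_\Lambda^*BU_\Lambda$ defines an automorphism of $\fA$. If $B$ is in the unit ball of $\fA_{Q_R(x)}$, then $\alpha(B)$ and $\alpha^{-1}(B)$ are within $C_de^{-R/2}$ of the unit ball of $\fA_{Q_{2R}(x)}$.
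\end{theorem}

\begin{proof}
We use Newton's iteration. Consider $H_0+D+W$, where $D,W$ are self-adjoint interactions with
\[
D_X=q_XD_Xq_X,\qquad\|D\|'_\kappa\le1/8,\qquad\|W\|_\kappa\le\eta .
\]
We look for a generator $A_X=|a_X\rangle\langle\delta_\emptyset|-|\delta_\emptyset\rangle\langle a_X|$, with $a_X=q_Xa_X$, such that $\Psi=W+[H_0+D,A]$ satisfies $q_Z\Psi_Z\delta_\emptyset=0$ for all $Z$. In terms of $v_X=H_0a_X$, this is the equation
\begin{equation}\label{eq:hom}
v_Z+\sum_{X\cup Y=Z,\ X\cap Y\neq\emptyset}D_YH_0^{-1}v_X=-q_ZW_Z\delta_\emptyset .
\end{equation}
We use the norm $\|v\|=\sup_x\sum_{X\ni x}e^{\kappa|X|}\sum_S[v_X(S)]$.

On $\mathcal D$ we have $|\sum_{y\in S}h_y|\ge|S|/2$, and $D_Y\delta_S=0$ unless $Y$ meets $S$. In the norm of the sum in \eqref{eq:hom}, the terms with $x\in X$ therefore contribute at most
\[
\sum_{X\ni x}e^{\kappa|X|}\sum_S[v_X(S)]\frac2{|S|}\sum_{Y\cap S\ne\emptyset}e^{\kappa|Y|}|D_Y|\le2\|D\|_\kappa\|v\| .
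\]
The terms with $x\in Y$ contribute at most $2\|D\|'_\kappa\|v\|$. The total is at most $\|v\|/2$, so \eqref{eq:hom} has a solution with $\|v\|\le2\eta$. Hence $\|A\|_\kappa\le4\eta$ and $\|[H_0,A]\|_\kappa\le2\eta$.

Since $\Psi$ is self-adjoint, $\Psi_X=c_X+q_X(\Psi_X-c_X)q_X$ with $c_X=\Psi_X(\emptyset,\emptyset)$. Up to constants, $e^{-A}(H_0+D+W)e^A=H_0+D^++W^+$, where
\[
D^+_X=D_X+q_X(\Psi_X-c_X)q_X,\qquad W^+=\sum_{n\ge1}(-\ad_A)^n\Big(\frac W{n!}+\frac{[H_0+D,A]}{(n+1)!}\Big).
\]
This identity holds in each finite $\Lambda$ if we keep only the terms with $X\subset\Lambda$. Suppose $64\eta\le\delta\le1$. By \eqref{eq:ad}, $\|[H_0+D,A]\|_{\kappa-\delta/2}\le C\eta/\delta$, and then
\[
\|D^+-D\|'_{\kappa-\delta}\le C\eta/\delta^2,\qquad\|W^+\|_{\kappa-\delta}\le C\eta^2/\delta^2 .
\]

We start from $D=0$, $W_X=\gamma J_XV_X$ and $\kappa=5$. Since $|W_X|\le|\gamma|2^{|X|}\|V_X\|$, we can take $\eta=|\gamma|$. At step $k\ge0$ we use $\delta=2^{-k-1}$. If $\gamma_0$ is small, induction shows that $\eta=16^{-k}|\gamma|$ is admissible at step $k$ and that $\|D\|'_\kappa\le C|\gamma|$ throughout. The interactions $D$ converge to some $\Phi$, and \eqref{eq:nf} holds with $U_\Lambda=e^{A^{(0)}_\Lambda}e^{A^{(1)}_\Lambda}\cdots$, where $A^{(k)}_\Lambda=\sum_{X\subset\Lambda}A^{(k)}_X$.

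For the last assertions we use a standard consequence of the Lieb--Robinson bound \cite[Sections 3 and 4]{NSY}. Suppose a self-adjoint time-dependent interaction has norm continuous terms and $\sup_{s,x}\sum_{X\ni x}e^{4|X|}\|\Psi_X(s)\|\le1$. Then its finite volume evolutions over $0\le s\le1$ converge strongly to an automorphism. This automorphism and its inverse map the unit ball of $\fA_{Q_R(x)}$ to within $C_dR^de^{-R}$ of the unit ball of $\fA_{Q_{2R}(x)}$.

The unitary $U_\Lambda^*$ is the propagator of such an interaction. It suffices to run $-iA^{(k)}$ during $[1-2^{-k},1-2^{-k-1}]$, multiplied by a tent function of integral one.
\end{proof}

\subsection{The effective potential and Agmon estimates}\label{sec:agmon}
From now on $|\gamma|\le\gamma_0$. Let $\cX$ be the set of nonempty finite subsets of $\Z^d$. For $S\in\cX$, put $S^r=\{y:\dist(y,S)\le r\}$. We give $\cX$ the Hausdorff metric
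\[
\rho(S,T)=\min\{r:\ S\subset T^r,\ T\subset S^r\},
\]
which measures displacement in $\Z^d$ and not the number of flipped spins. A \emph{weight} is a function $F:\cX\to\R$ with $|F(S)-F(T)|\le\rho(S,T)$. We regard it as a multiplication operator on $\ell^2(\cX)$. Let $N=\sum_xn_x$.

\begin{lem}\label{lem:form}
Let $\Psi=\sum_X\Psi_X$, where $\Psi_X=q_X\Psi_Xq_X\in\fA_X$, the sets $X$ are connected, and $\sup_x\sum_{X\ni x}e^{2|X|}\|\Psi_X\|\le c$. For every weight $F$ and all finitely supported $\varphi,\psi$,
\[
|\ip\varphi{e^F\Psi e^{-F}\psi}|\le c\|N^{1/2}\varphi\|\|N^{1/2}\psi\|,\qquad\|e^F\Psi e^{-F}\psi\|\le c\|N\psi\| .
\]
\end{lem}

\begin{proof}
Fix the configuration outside $X$. Then $\Psi_X$ acts among configurations that meet $X$, and any two of these are at distance at most $|X|$. Hence
\[
|\ip\varphi{e^F\Psi_Xe^{-F}\psi}|\le e^{|X|}\|\Psi_X\|\|q_X\varphi\|\|q_X\psi\| .
\]
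Summing over $X$, the first bound follows from Cauchy--Schwarz and $q_X\le\sum_{x\in X}n_x$. On the same configurations $F+\frac12\ln N$ varies by at most $2|X|$, so the first bound also holds with this function in place of $F$. Applying it to $N^{-1/2}\varphi$ and $N^{1/2}\psi$ gives the second bound.
\end{proof}

For $Y\subset\Z^d$, define
\[
K_Y=H_0+\sum_{X\subset Y}\Phi_X,\qquad K=K_{\Z^d},
\]
on $\C\delta_\emptyset\oplus\ell^2(\cX)$. By Lemma \ref{lem:form} and the Kato--Rellich theorem, these operators are self-adjoint on the domain of $N$, and the finitely supported vectors form a core. They annihilate $\delta_\emptyset$. The lemma also gives the effective potential bound
\begin{equation}\label{eq:eff}
\re\ip\psi{e^FK_Ye^{-F}\psi}\ge\sum_x(h_x-\varepsilon)\ip\psi{n_x\psi}\ge\tfrac12\ip\psi{N\psi}.
\end{equation}

By \eqref{eq:nf} and \eqref{eq:eff}, $U_\Lambda\delta_\emptyset$ is the unique ground state of $H_\Lambda$. Thus $\omega(B)=\ip{\delta_\emptyset}{\alpha(B)\delta_\emptyset}$. The GNS representation is obtained by letting $B$ act as $\alpha(B)$, with $\Omega=\delta_\emptyset$. Moreover $K_\Lambda\to K$ on the core, so $e^{itK_\Lambda}\to e^{itK}$ strongly. Taking this limit in the dynamics generated by \eqref{eq:nf} shows that $H=K$. We now work on $\ell^2(\cX)$.

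We may assume that $E$ is an integer. Put
\[
\nu=2E+4,\qquad\cX_\nu=\{S\in\cX:|S|\le\nu\},\qquad P=\1_{\cX_\nu},\qquad P^\perp=1-P .
\]
In the rest of this section, $\lambda\le E+1$ is real, and constants $C$ depend only on $d,E,M,C_0$. The next lemma says that the configurations outside $\cX_\nu$ form a classically forbidden region.

\begin{lem}[Agmon estimate]\label{lem:agmon}
Let $\psi$ be finitely supported. Suppose that, at each $S\notin\cX_\nu$, either $\psi$ or $(K_Y-\lambda)\psi$ vanishes. Then $\|e^F\psi\|\le C\|Pe^F\psi\|$ for every weight $F$.
\end{lem}

\begin{proof}
Let $\varphi=e^F\psi$. By \eqref{eq:eff} and Lemma \ref{lem:form},
\[
0=\re\ip{P^\perp\varphi}{e^F(K_Y-\lambda)e^{-F}\varphi}\ge\|P^\perp\varphi\|^2-\varepsilon\nu\|P^\perp\varphi\|\|P\varphi\| .\qedhere
\]
\end{proof}

\subsection{Wegner estimates}\label{sec:wegner}
Let $Y$ be finite. For a family $\cS$ of nonempty subsets of $Y$, let $K_Y^\cS$ be the compression of $K_Y$ to $\ell^2(\cS)$. It depends only on the fields and couplings in $Y$. By \eqref{eq:eff} and the min-max principle,
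\begin{equation}\label{eq:count}
K_Y^\cS\text{ has at most }(|Y|+1)^\nu\text{ eigenvalues in }(-\infty,E+2].
\end{equation}
When $\cS$ consists of all nonempty subsets of $Y$, the space $\ell^2(\cS)$ is invariant under $K_Y$, and we write $G_Y=(K_Y^\cS-\lambda)^{-1}$.

The operator $K_Y$ need not be monotone in a single field $h_x$. It is monotone, however, in slowly varying directions. Let $w:\Z^d\to(0,1]$ satisfy $w_x\le e^{|x-y|}w_y$. Put $N_w=\sum_xw_xn_x$, and let $K_Y(z)$ be $K_Y$ with $h$ replaced by $h+zw$. The term $\Phi_X(h+zw)$ is holomorphic for $|z|<1/(2\max_Xw)$. For $|z|\le1/4$, Cauchy's estimate gives
\[
\|\partial_z\Phi_X\|\le4|\Phi_X|\max_Xw\le4e^{|X|}|\Phi_X|\min_Xw .
\]
Using $q_X\le\sum_{x\in X}n_x$ and $4\varepsilon\le1/2$, we obtain
\begin{equation}\label{eq:mono}
\big|\ip\psi{(K_Y'(z)-N_w)\psi}\big|\le\tfrac12\ip\psi{N_w\psi},\qquad|z|\le1/4 .
\end{equation}

By \eqref{eq:field}, replacing $h$ by $h+tw$ changes the probability of an event that depends on the fields in $Y$ by at most $C_0|t|\sum_{x\in Y}w_x$. Suppose that a real function $u$ of these fields satisfies $u(h-tw)\le u(h)-t/4$ for $0<t\le1/4$. Taking $t=9\eta$ with $\eta\le1/36$, we find
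\begin{equation}\label{eq:shift}
\PP\{|u(h)|\le\eta\}\le\PP\{u(h-tw)<-\eta\}-\PP\{u(h)<-\eta\}\le9C_0|Y|\eta .
\end{equation}

\begin{lem}\label{lem:wegner}
For every fixed value of the couplings, all $\eta,\Gamma>0$, and all nonempty $U,U'\subset Y$,
\begin{align}
\PP\{\dist(\lambda,\operatorname{spec}K_Y^\cS)\le\eta\}&\le C|Y|^{\nu+1}\eta,\label{eq:wegner}\\
\PP\{|G_Y(U',U)|>\Gamma\}&\le C\Gamma^{-1/4}.\label{eq:local}
\end{align}
\end{lem}

\begin{proof}
We may assume that $\eta$ is small and $\Gamma$ is large. Take $w=1$. By \eqref{eq:mono}, each ordered eigenvalue of $K_Y^\cS(t)$ increases with speed at least $1/2$. So \eqref{eq:wegner} follows from \eqref{eq:count} and \eqref{eq:shift}.

The bound \eqref{eq:local} is a variant of the estimates for dissipative operators in \cite{AENSS}. Choose $x\in U$ and $x'\in U'$, and let $w_y=\max(e^{-|y-x|},e^{-|y-x'|})$. Then $\sum_yw_y\le C$, and $N_w\ge1$ at $U$ and at $U'$. Let $v$ be a unit vector in the span of $\delta_U$ and $\delta_{U'}$.

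Integrating \eqref{eq:mono} along a vertical segment gives $\im K_Y(z)\ge\frac12(\im z)N_w$ in the half disc $\{|z|<1/4,\ \im z>0\}$. There $\varphi=(K_Y(z)-\lambda)^{-1}v$ is well defined, and $g(z)=\ip v\varphi$ satisfies
\[
-\im g(z)\ge\tfrac12(\im z)\ip\varphi{N_w\varphi}\ge\tfrac12(\im z)|g(z)|^2 .
\]
Thus $|g(i/8)|\le16$, and $\re\sqrt{ig}$ is a nonnegative harmonic function which is at least $\sqrt{|g|/2}$. The harmonic measure of the half disc at $i/8$ has a density bounded below on $[-1/8,1/8]$. Therefore $\int_{-1/8}^{1/8}|g(t)|^{1/2}\,dt\le C$.

Now average the inequality $\PP\{|g(0)|>\Gamma\}\le\PP\{|g(t)|>\Gamma\}+Ct$ over $0\le t\le\Gamma^{-1/4}$. This gives $\PP\{|g(0)|>\Gamma\}\le C\Gamma^{-1/4}$, and \eqref{eq:local} follows by polarization.
\end{proof}

\subsection{Multiscale analysis}\label{sec:msa}
For $S\in\cX_\nu$ and an integer $L\ge2$, let $B_L(S)=\{T\in\cX:\rho(S,T)\le L\}$. This ball has exponentially many elements, but at most $L^C$ of them lie in $\cX_\nu$, and $N\le CL^d$ on it. Let $K^{S,L}$ be the compression of $K_{S^{2L}}$ to $B_L(S)$, and let $G^{S,L}(\lambda)=(K^{S,L}-\lambda)^{-1}$. Vectors on the ball are extended by zero. For $0<m\le1$ and $E'\le E+1$, define
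\begin{align*}
g_m(S,L,\lambda)&=\big\|e^{m\rho(S,\cdot)}G^{S,L}(\lambda)\delta_S\big\|,\\
p(L,E',m)&=\sup_{S\in\cX_\nu}\ \sup_{\lambda\le E'}\ \PP\big\{g_m(S,L,\lambda)>e^{L^{3/4}}\big\},
\end{align*}
with $g_m=\infty$ if $\lambda$ is an eigenvalue. The function $p$ is nondecreasing in $E'$ and $m$. By \eqref{eq:eff},
\begin{equation}\label{eq:base}
g_m(S,L,\lambda)\le2\quad\text{for }\lambda\le0,\qquad\text{so}\quad p(L,0,m)=0 .
\end{equation}

We need three lemmas. The first turns a bound on $g_m$ into a bound on solutions.

\begin{lem}\label{lem:res}
Let $T\in\cX_\nu$ and $Y\supset T^{2\ell}$, and suppose $g_m(T,\ell,\lambda)<\infty$. Put $\varphi=G^{T,\ell}(\lambda)\delta_T$ and $\xi=(K_Y-\lambda)\varphi-\delta_T$. Then
\begin{equation}\label{eq:res}
\big\|e^{m\max(\ell,\rho(T,\cdot))}\xi\big\|\le C\ell^dg_m(T,\ell,\lambda).
\end{equation}
If $\psi$ is finitely supported and $(K_Y-\lambda)\psi=0$ on $B_\ell(T)$, then
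\begin{equation}\label{eq:sub}
|\psi(T)|\le C\ell^dg_m(T,\ell,\lambda)\,\big\|e^{-m\max(\ell,\rho(T,\cdot))}\psi\big\| .
\end{equation}
\end{lem}

\begin{proof}
We have
\[
\xi=\1_{\rho(T,\cdot)>\ell}\sum_{X\subset T^{2\ell}}\Phi_X\varphi+\sum_{X\subset Y,\ X\not\subset T^{2\ell}}\Phi_X\varphi .
\]
Apply Lemma \ref{lem:form} with $F=m\rho(T,\cdot)$ to both sums. In the second, only sets $X$ that meet $T^\ell$ contribute, and these have $|X|>\ell$. There we may take $c=\varepsilon e^{-2\ell}$, which absorbs the extra factor $e^{m\ell}$. This proves \eqref{eq:res}. The identity $0=\ip\varphi{(K_Y-\lambda)\psi}=\psi(T)+\ip\xi\psi$ then gives \eqref{eq:sub}.
\end{proof}

The second lemma reduces configurations of large diameter to a lower energy.

\begin{lem}\label{lem:split}
If $T\in\cX_\nu$, $\diam T>5\nu\ell$ and $\lambda\le E'$, then
\[
\PP\big\{g_m(T,\ell,\lambda)>2e^{\ell^{3/4}}\big\}\le\ell^C\,p(\ell,E'-\tfrac12,m).
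\]
\end{lem}

\begin{proof}
We can write $T=T_1\cup T_2$ with $T_1,T_2$ nonempty and $\dist(T_1,T_2)>5\ell$. Then $B_\ell(T)=B_\ell(T_1)\times B_\ell(T_2)$. No connected subset of $T^{2\ell}$ meets both $T_1^{2\ell}$ and $T_2^{2\ell}$, so
\[
K^{T,\ell}=K^{T_1,\ell}\otimes1+1\otimes K^{T_2,\ell},
\]
and the two operators are independent. On the product, $e^{m\rho(T,\cdot)}\le e^{m\rho(T_1,\cdot)}\otimes1+1\otimes e^{m\rho(T_2,\cdot)}$. For each of these two terms we diagonalize the other factor, and get
\[
g_m(T,\ell,\lambda)\le\max_{\lambda_2}g_m(T_1,\ell,\lambda-\lambda_2)+\max_{\lambda_1}g_m(T_2,\ell,\lambda-\lambda_1),
\]
where $\lambda_i$ runs over the eigenvalues of $K^{T_i,\ell}$. All of these are at least $1/2$. Those above $E+2$ are covered by \eqref{eq:base}, and by \eqref{eq:count} there are at most $\ell^C$ others. We condition on one operator and take a union bound for the other.
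\end{proof}

The third lemma is deterministic. It collects the decay from successive shells.

\begin{lem}\label{lem:shell}
Let $S\in\cX_\nu$, $2\le\ell\le L$, $0<m\le1$ and $\Gamma\ge1$, and write $\rho_S=\rho(S,\cdot)$. Suppose that
\begin{equation}\label{eq:nonres}
\big\|(K_{S^{2L}}^{\cS}-\lambda)^{-1}\big\|\le\Gamma\quad\text{for }\cS=\{R<\rho_S\le L\},\ R=-1,\dots,L-1 .
\end{equation}
Let $\psi=G^{S,L}(\lambda)\delta_S$. Call an integer $j\in[3,L/\ell-2]$ good if
\begin{equation}\label{eq:good}
|\psi(T)|\le\Gamma\,\big\|e^{-m\max(\ell,\rho(T,\cdot))}\psi\big\|
\end{equation}
for all $T\in\cX_\nu$ with $|\rho_S(T)-j\ell|\le\ell$. If $k(R)$ is the number of good $j\le R/\ell$, then
\[
\|\1_{\rho_S\ge R}\,\psi\|\le\Gamma\big(L^C\Gamma^2e^{-m\ell}\big)^{k(R)} .
\]
\end{lem}

\begin{proof}
Put $a(R)=\|e^{-m(R-\rho_S)_+}\psi\|$ and $b(R)=\|e^{-m|R-\rho_S|}\psi\|$. The function $a$ is nonincreasing, it dominates $\|\1_{\rho_S\ge R}\psi\|$, and $a(0)\le\Gamma$. So it suffices to show that $a(R)\le L^C\Gamma^2e^{-m\ell}a(R-\ell)$ when $R=j\ell$ with $j$ good.

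On $\cS=\{R<\rho_S\le L\}$, the equation for $\psi$ reads
\[
(K_{S^{2L}}^\cS-\lambda)\1_\cS\psi=-\1_\cS\sum_{X\subset S^{2L}}\Phi_X\1_{\rho_S\le R}\,\psi .
\]
By \eqref{eq:nonres} and Lemma \ref{lem:form} with $F=-m(R-\rho_S)_+$, we get $a(R)\le CL^d\Gamma\,b(R)$. By Lemma \ref{lem:agmon},
\[
b(R)\le L^C\max_{T\in\cX_\nu}e^{-m|R-\rho_S(T)|}|\psi(T)| .
\]

Note that $e^{-m\ell}a(R-\ell)=\|e^{-m\max(\ell,R-\rho_S)}\psi\|$. This quantity bounds each term of the maximum with $|R-\rho_S(T)|>\ell$. For the other $T$ we use \eqref{eq:good} and the inequality
\[
|R-\rho_S(T)|+\max(\ell,\rho(T,T'))\ge\max(\ell,R-\rho_S(T')),\qquad T'\in\cX .
\]
They show that these terms are at most $\Gamma e^{-m\ell}a(R-\ell)$.
\end{proof}

Every $T$ that occurs in \eqref{eq:good} has $2\ell\le\rho(S,T)\le L-\ell$. Hence $B_\ell(T)\subset B_L(S)\setminus\{S\}$, and \eqref{eq:sub} applies to $\psi$ with $Y=S^{2L}$. We can now raise the energy by $1/2$.

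\begin{lem}\label{lem:msa}
For each $0<\zeta\le1/8$ there is $L_*=L_*(\zeta,d,E,M,C_0)$ with the following property. Let $L_0\ge L_*$ be an integer, $L_0^{-1/5}\le m\le1$ and $E'\le E+1$. Suppose that
\begin{align*}
p(L,E'-\tfrac12,m)&\le e^{-L^{3\zeta}}&&\text{for }L\ge L_0,\\
p(L,E',m)&\le e^{-L^\zeta}&&\text{for }L_0\le L<L_0^2 .
\end{align*}
Then $p(L,E',m/2)\le e^{-L^\zeta}$ for all $L\ge L_0$.
\end{lem}

\begin{proof}
Put $m_L=m$ for $L_0\le L<L_0^2$. For $L\ge L_0^2$, put $\ell=\lfloor\sqrt L\rfloor$ and $m_L=m_\ell-3\ell^{-1/4}$. For large $L_*$ we have $m_L\ge m-6L_0^{-1/4}\ge m/2$. We prove $p(L,E',m_L)\le e^{-L^\zeta}$ by induction on $L$.

Fix $L\ge L_0^2$, $S\in\cX_\nu$ and $\lambda\le E'$. Put $k=\lceil\ell^{1/4}\rceil$ and $\Gamma=2C\ell^de^{\ell^{3/4}}$, where $C\ge1$ is the constant in \eqref{eq:sub}. Call $T\in\cX_\nu\cap B_L(S)$ bad if $g_{m_\ell}(T,\ell,\lambda)>2e^{\ell^{3/4}}$. Consider the following conditions:
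\begin{enumerate}
\item[(a)] the bound \eqref{eq:nonres} holds;
\item[(b)] every bad $T$ has $\diam T\le5\nu\ell$;
\item[(c)] there do not exist $k$ bad configurations whose sets $T^{2\ell}$ are pairwise disjoint.
\end{enumerate}
We use \eqref{eq:wegner} for (a), Lemma \ref{lem:split} for (b), and independence and the induction hypothesis for (c). The probability that one of them fails is at most
\[
L^Ce^{-\ell^{3/4}}+L^Ce^{-\ell^{3\zeta}}+\big(L^Ce^{-\ell^\zeta}\big)^k\le e^{-L^\zeta}
\]
for large $L_*$, because $3/4$, $3\zeta$ and $\zeta+1/4$ all exceed $2\zeta$.

Assume (a)--(c), and take a maximal family of bad configurations with disjoint sets $T^{2\ell}$. It has fewer than $k$ members, and every bad configuration is within distance $(5\nu+4)\ell$ of one of them. By \eqref{eq:sub}, all but $Ck$ of the integers $1\le j\le L/\ell$ are good in Lemma \ref{lem:shell}, applied with $m_\ell$. Since $L^C\Gamma^2e^{-m_\ell\ell}\le e^{-m_L\ell}$, that lemma gives
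\[
\|\1_{\rho_S\ge R}\psi\|\le\Gamma e^{Ck\ell}e^{-m_LR},\qquad0\le R\le L .
\]
As $k\ell\le2L^{5/8}$, we conclude that $g_{m_L}(S,L,\lambda)\le(L+1)\Gamma e^{Ck\ell}\le e^{L^{3/4}}$.
\end{proof}

\begin{theorem}\label{thm:green}
There are positive constants $\gamma_E,m,\zeta,L_0$, depending only on $d,E,M,C_0$, such that for $|\gamma|\le\gamma_E$,
\begin{equation}\label{eq:G}
p(L,E+1,m)\le e^{-L^\zeta}\qquad\text{for all }L\ge L_0 .
\end{equation}
\end{theorem}

\begin{proof}
For $0\le q\le2E+2$, put $m_q=2^{-q}$ and $\zeta_q=3^{-q}/8$. Choose $L_0$ large enough for Lemma \ref{lem:msa} to apply with all these values.

Let $L_0\le L<L_0^2$ and $\eta=2e^{-L^{3/4}}$. By \eqref{eq:wegner}, after enlarging $L_0$, we have $\|G^{S,L}(\lambda)\|\le1/\eta$ with probability at least $1-e^{-L^{1/8}}$. By Lemma \ref{lem:form},
\[
\big\|e^{\rho(S,\cdot)}K^{S,L}e^{-\rho(S,\cdot)}-K^{S,L}\big\|\le C\varepsilon L^d .
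\]
Choose $\gamma_E\le\gamma_0$ so that this is at most $\eta/2$ for all such $L$. A Neumann series then gives $g_1(S,L,\lambda)\le2/\eta$. Thus $p(L,E+1,1)\le e^{-L^{1/8}}$ for $L_0\le L<L_0^2$.

Starting from \eqref{eq:base}, Lemma \ref{lem:msa} now gives $p(L,q/2,m_q)\le e^{-L^{\zeta_q}}$ for $L\ge L_0$, by induction on $q$. The case $q=2E+2$ is \eqref{eq:G}.
\end{proof}

\subsection{From Green's functions to localization}\label{sec:dyn}
It remains to pass from one energy to all energies at once. Reductions of this kind appear in \cite{ETV,Ch}. To keep an exponential rate we use the Remez inequality \cite[Section 5.1]{BE} in the following form. If a real polynomial of degree at most $n$ is bounded by $1$ in absolute value on a measurable subset of an interval, of at least half its length, then it is bounded by $8^n$ on the interval.

In this subsection, $\sup_f$ runs over the Borel functions with $|f|\le\1_{[0,E]}$, and constants may also depend on those in \eqref{eq:G}.

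\begin{theorem}\label{thm:loc}
Suppose that $|\gamma|\le\gamma_0$ and that \eqref{eq:G} holds for some $m,\zeta,L_0>0$. Then there are $\mu,\zeta',C>0$ such that, for all $S,T\in\cX_\nu$,
\begin{equation}\label{eq:corr}
\PP\Big\{\sup_f|\ip{\delta_T}{f(K)\delta_S}|>Ce^{-\mu\rho(S,T)}\Big\}\le Ce^{-\rho(S,T)^{\zeta'}} .
\end{equation}
Moreover, statements (i) and (ii) of Theorem \ref{thm:main} hold.
\end{theorem}

\begin{proof}
\textbf{Step 1: proof of \eqref{eq:corr}.} We may assume that $\zeta\le1/8$ and that $L=\lfloor\rho(S,T)/3\rfloor$ is large. Put $\eta=e^{-L^\zeta/2}$ and
\[
\Sigma_S=\{\lambda\in[0,E]:\dist(\lambda,\operatorname{spec}K^{S,L})>\eta\}.
\]
By \eqref{eq:G}, Fubini's theorem and Markov's inequality, with probability at least $1-C\eta$ the set of $\lambda\in[-1,E+1]$ with $g_m(S,L,\lambda)>e^{L^{3/4}}$ has measure at most $\eta/100$. Assume this, and let $\lambda_0\in\Sigma_S$.

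The function
\[
\xi(z)=(K-z)G^{S,L}(z)\delta_S-\delta_S=(K-K^{S,L})G^{S,L}(z)\delta_S
\]
is holomorphic for $|z-\lambda_0|\le\eta/2$, with norm at most $CL^d/\eta$. On $I=[\lambda_0-\eta/100,\lambda_0+\eta/100]$ it differs from its Taylor polynomial $\xi_n$ of degree $n$ at $\lambda_0$ by at most $CL^d50^{-n}/\eta$. By \eqref{eq:res}, $\|\xi\|\le CL^de^{L^{3/4}-mL}$ on at least half of $I$. We apply the Remez inequality to $\re\ip v{\xi_n}$ for unit vectors $v$, with $n=\lfloor mL/4\rfloor$, and obtain
\[
\|\xi(\lambda_0)\|\le CL^d8^n\big(e^{L^{3/4}-mL}+50^{-n}/\eta\big)\le e^{-mL/3}=:\delta .
\]

Since $\delta_S=(K-\lambda_0)G^{S,L}(\lambda_0)\delta_S-\xi(\lambda_0)$, we get $\|\1_{[\lambda_0-\delta\eta,\lambda_0+\delta\eta]}(K)\delta_S\|\le2\delta$. The set $\Sigma_S$ is covered by at most $C/(\delta\eta)$ such intervals. Hence
\begin{equation}\label{eq:mass}
\|\1_{\Sigma_S}(K)\delta_S\|^2\le C\delta/\eta\le e^{-mL/4}.
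\end{equation}
The same bound holds for $T$, with the same probability.

Exchanging $S$ and $T$ if necessary, choose $x\in T$ with $\dist(x,S)\ge3L$, and let $w_y=e^{-(|y-x|-L)_+}$. Then $N_w\ge1$ on $B_L(T)$, while $N_w\le CL^de^{-L}\le1/6$ on $B_L(S)$. By \eqref{eq:mono}, in the direction $w$ the eigenvalues of $K^{T,L}$ increase with speed at least $1/2$, and those of $K^{S,L}$ with speed at most $1/4$.

Apply \eqref{eq:shift} to their differences and use \eqref{eq:count}. With probability at least $1-L^C\eta$, the parts of the two spectra below $E+1$ are more than $2\eta$ apart. Then $\Sigma_S\cup\Sigma_T=[0,E]$, and \eqref{eq:mass} gives $\sup_f|\ip{\delta_T}{f(K)\delta_S}|\le2e^{-mL/8}$. This proves \eqref{eq:corr}.

\smallskip
\textbf{Step 2: configurations outside $\cX_\nu$.} Let $K_\perp=P^\perp KP^\perp$ on the range of $P^\perp$. Let $z$ run over the contour $\dist(z,[0,E])=1$, and put $f_z(\lambda)=f(\lambda)/(\lambda-z)$, so that $|f_z|\le\1_{[0,E]}$. We have
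\[
(K_\perp-z)P^\perp f_z(K)=P^\perp f(K)-P^\perp KPf_z(K).
\]
Since $K_\perp\ge E+2$, its resolvent is holomorphic inside the contour. Multiplying by it and integrating gives
\[
P^\perp f(K)=\frac1{2\pi i}\oint(K_\perp-z)^{-1}P^\perp KPf_z(K)\,dz .
\]
For a bounded weight $F$, \eqref{eq:eff} gives $\|e^F(K_\perp-z)^{-1}e^{-F}\|\le1$, and Lemma \ref{lem:form} gives $\|e^FP^\perp KPe^{-F}\|\le\varepsilon\nu$. Therefore, for every vector $v$,
\begin{equation}\label{eq:lift}
\sup_f\|e^Ff(K)v\|\le C\sup_f\|e^FPf(K)v\| .
\end{equation}
By truncation, \eqref{eq:lift} extends to all weights $F\le0$.

Fix $x\in\Z^d$, and let $\Pi_R$ be the projection onto the configurations contained in $Q_R(x)$, including $\emptyset$. Put $D(S)=\max_{y\in S}|y-x|$, $F_1=-(2R-D)_+$ and $F_2=-(D-R)_+$. These are weights. Using \eqref{eq:lift} once for each side, we get
\[
\sup_f\|(1-\Pi_{2R})f(K)\Pi_R\|\le C\sup_f\|e^{F_1}Pf(K)Pe^{F_2}\| .
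\]
At the cost of an error $Ce^{-R/3}$, we may keep on the right only the entries $(T,S)$ with $D(T)\ge5R/3$ and $D(S)\le4R/3$. These have $\rho(S,T)\ge R/3$. There are at most $CR^{d\nu}$ such $S$, and at most $Ck^{d\nu}$ configurations $T\in\cX_\nu$ at distance $k$ from each of them. We apply \eqref{eq:corr} to all these pairs and bound the norm by the Hilbert--Schmidt norm. After decreasing $\mu$ and $\zeta'$, this gives
\begin{equation}\label{eq:cube}
\PP\Big\{\sup_f\|(1-\Pi_{2R})f(K)\Pi_R\|>Ce^{-\mu R}\Big\}\le Ce^{-R^{\zeta'}} .
\end{equation}

\smallskip
\textbf{Step 3: return to the original spins.} We claim that a vector with $\|\psi\|\le1$ is
\begin{equation}\label{eq:back}
C\big(\|(1-\Pi_R)\psi\|+e^{-R/2}\big)\text{-localized in }Q_{2R}(x).
\end{equation}
Indeed, $\Pi_R\psi=\|\Pi_R\psi\|\,u\delta_\emptyset$ for some unitary $u\in\fA_{Q_R(x)}$. In the GNS representation, $u\delta_\emptyset$ is the vector obtained by applying the observable $\alpha^{-1}(u)$ to $\Omega$. By Theorem \ref{thm:nf}, this unitary is within $Ce^{-R/2}$ of the unit ball of $\fA_{Q_{2R}(x)}$. It therefore also commutes, up to an error $Ce^{-R/2}\|B\|$, with each $B$ supported outside that cube. These two facts give \eqref{eq:back}.

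If $A$ is in the unit ball of $\fA_{Q_R(x)}$, then $A\Omega=\alpha(A)\delta_\emptyset$ is within $Ce^{-R/2}$ of the range of $\Pi_{2R}$. Statement (ii) follows from \eqref{eq:cube} at radius $2R$ and \eqref{eq:back} at radius $4R$.

For (i), take $x=0$. By the Borel--Cantelli lemma, almost surely we have $\sup_f\|(1-\Pi_{2R})f(K)\delta_S\|\le Ce^{-\mu R}$ for every finite $S$ and all large $R$. Since $\Pi_{2R}$ has finite rank, the orbit $\{e^{-itK}\1_{[0,E]}(K)\delta_S:t\in\R\}$ is precompact. By the RAGE theorem, $K$ has no continuous spectrum in $[0,E]$. For an eigenvalue $\lambda\le E$, the vectors $\1_{\{\lambda\}}(K)\delta_S$ span a dense subspace of the eigenspace and obey the same exponential bound. The Gram--Schmidt process and \eqref{eq:back} give the required basis, again with a smaller $\mu$.
\end{proof}

Theorems \ref{thm:green} and \ref{thm:loc} together prove Theorem \ref{thm:main}.

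\section{Spin chains at all energies}\label{sec:chain}

In Section \ref{sec:loc}, we took $\gamma$ smaller than $\gamma_0$ only to verify the second hypothesis of Lemma \ref{lem:msa}. For chains with weak bonds, this hypothesis follows from the first.

\begin{lem}\label{lem:restart}
Let $d=1$, $|\gamma|\le\gamma_0$ and $E'\le E+1$, and assume \eqref{eq:weak}. Suppose that $p(L,E'-\frac12,m_0)\le e^{-L^{\zeta_0}}$ for all large $L$, where $0<m_0\le1/2$ and $\zeta_0>0$. Then there is $\zeta_1>0$ such that
\[
p(L,E',L^{-1/10})\le e^{-L^{\zeta_1}}\qquad\text{for all large }L .
\]
\end{lem}

\begin{proof}
Fix $S\in\cX_\nu$ and $\lambda\le E'$. Throughout, $L$ is large, and $c>0$ denotes constants that may depend on $m_0$ but not on $L,S,\lambda$. Put
\[
\ell=\lfloor L^{1/10}\rfloor,\qquad\tau=\ell^{-1/(4\beta)},\qquad r=\lfloor\ell^\delta\rfloor,\qquad s=\lfloor r/(10\nu)\rfloor .
\]
Here $0<\delta\le1/8$ is fixed so small that
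\begin{equation}\label{eq:delta}
r^{2\nu+1}\tau^{1/8}\to0\qquad\text{as }L\to\infty .
\end{equation}
For a bond $b$, let $\cU_b=\{U\in\cX_\nu:U\subset b^{2r}\}$. This family has at most $Cr^\nu$ elements.

\smallskip
\textbf{Step 1: barriers.} Let $k=\lfloor\sqrt\ell\rfloor$. For $i\in\Z$, let $b_i$ be the leftmost bond in $[2ik,(2i+1)k]$ that minimizes $|J_b|$. Let $I_i$ be the finite interval obtained by cutting $b_{i-1}$ and $b_{i+1}$. We call $i$ \emph{closed} if $|J_{b_{i-1}}|,|J_{b_{i+1}}|\le\tau$ and
\[
|G_{I_i}(U',U)|\le\tau^{-1/2}\quad\text{for all }U\in\cU_{b_i}\text{ and }U'\in\cU_{b_{i-1}}\cup\cU_{b_{i+1}}\text{ with }U'\subset I_i .
\]
We use \eqref{eq:weak} for the first condition, and \eqref{eq:local}, conditionally on the couplings, for the second. The probability that $i$ is not closed is at most
\[
2(1-\ell^{-1/4})^k+Cr^{2\nu}\tau^{1/8}.
\]
This is where we need \eqref{eq:local} to be independent of the length of $I_i$.

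Call $b_i$ a \emph{barrier} if every $j$ with $|j-i|\le r$ is closed. By \eqref{eq:delta}, this has probability at least $1/2$. It depends only on the disorder within distance $Crk$ of $2ik$. An interval of length $\ell/20$ therefore allows at least $\ell^{1/4}$ independent trials.

Consider the following conditions, where $\Gamma=e^{\sqrt r}$:
\begin{enumerate}
\item[(a)] the bound \eqref{eq:nonres} holds, and $\|G_I\|\le\Gamma$ for every interval $I\subset S^{2L}$;
\item[(b)] $g_{m_0}(U,s,\lambda)\le2e^{s^{3/4}}$ for every $U\in\cX_\nu\cap B_L(S)$ with $\diam U>r/2$;
\item[(c)] every interval in $S^{2L}$ of length at least $\ell/20$ contains a barrier.
\end{enumerate}
By \eqref{eq:wegner}, Lemma \ref{lem:split} and the preceding paragraph, they all hold outside an event of probability at most
\[
L^C\big(e^{-\sqrt r}+e^{-s^{\zeta_0}}+2^{-\ell^{1/4}}\big)\le e^{-L^{\zeta_1}}
\]
for some $\zeta_1>0$. We assume (a)--(c) from now on.

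Let $\psi=G^{S,L}(\lambda)\delta_S$, and fix $T\in\cX_\nu$ with $2\ell\le\rho(S,T)\le L-\ell$. Then $(K_{S^{2L}}-\lambda)\psi=0$ on $B_\ell(T)$. We will show that
\begin{equation}\label{eq:claim}
|\psi(T)|\le e^{-cr}\cM,\qquad\text{where }\cM=\big\|e^{-m_0(\rho(T,\cdot)-\ell)_+}\psi\big\| .
\end{equation}

\smallskip
\textbf{Step 2: configurations of large diameter are negligible.} Let $U\in\cX_\nu\cap B_{\ell-s}(T)$ with $\diam U>r/2$. By the triangle inequality, $\max(s,\rho(U,\cdot))\ge s+(\rho(T,\cdot)-\ell)_+$. So (b) and \eqref{eq:sub} give
\begin{equation}\label{eq:wide}
|\psi(U)|\le Cse^{s^{3/4}-m_0s}\cM\le e^{-cr}\cM .
\end{equation}
This proves \eqref{eq:claim} if $\diam T>r/2$. We now assume that $\diam T\le r/2$, fix $x\in T$, and put $Z=[x-\ell/2,x+\ell/2]$. Every nonempty subset of $Z$ is within distance $(\ell+r)/2$ of $T$.

For a family $\cS$ of nonempty subsets of $Z$, let $\cS^+=\{U\in\cX_\nu:\rho(U,\cS)\le r/10\}$. We apply Lemma \ref{lem:agmon} with $F=-\rho(\cdot,\cS)$. Since $\rho(\cdot,\cS)\ge(\rho(T,\cdot)-\ell)_+$ and $m_0\le1/2$, we get
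\begin{equation}\label{eq:family}
\|\1_\cS\psi\|\le C\|\1_{\cS^+}\psi\|+Ce^{-r/20}\cM .
\end{equation}
In particular, take $\cS_1=\{U\subset Z:\diam U\ge3r/4\}$. Each of the at most $\ell^C$ members of $\cS_1^+$ has diameter greater than $r/2$ and satisfies \eqref{eq:wide}. Hence
\begin{equation}\label{eq:wide2}
\|\1_{\cS_1}\psi\|\le e^{-cr}\cM .
\end{equation}

\smallskip
\textbf{Step 3: an interval between two weak bonds.} Let $I$ be the interval cut out by two bonds $b,b'\subset[x-\ell/4,x+\ell/4]$ with $|J_b|,|J_{b'}|\le\tau$. Let $U\in\cX_\nu$ with $U\subset I$, and put $\varphi=G_I\delta_U$. We claim that
\begin{equation}\label{eq:link}
|\psi(U)|\le Cr^\nu\tau\Big(\max_{\cU_b}|\varphi|\max_{\cU_b}|\psi|+\max_{\cU_{b'}}|\varphi|\max_{\cU_{b'}}|\psi|\Big)+e^{-cr}\cM .
\end{equation}

The vector $\varphi$ is supported in $B_\ell(T)$, so $\ip\varphi{(K_{S^{2L}}-\lambda)\psi}=0$. This means that
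\[
\psi(U)=-\sum_X\ip{\Phi_X\varphi}\psi ,
\]
where the sum is over the intervals $X\subset S^{2L}$ that contain $b$ or $b'$.

For the terms with $|X|>r/4$, we use Lemma \ref{lem:form} with the weight $m_0(\rho(T,\cdot)-\ell)_+$, which vanishes on the support of $\varphi$. Since $\|N\varphi\|\le\ell\Gamma$, their sum is at most $e^{-r/2}\ell\Gamma\cM$ in absolute value.

Let $\Psi$ be the sum of the remaining $\Phi_X$ with $X\supset b$. The factor $j_X$ in Section \ref{sec:pre} gives $\|\Psi\|\le\tau$. Let $\cS_2$ be the family of nonempty subsets of $b^r$. The vector $\Psi\varphi$ is supported on subsets of $Z$ that meet $b^{r/4}$, and each of these belongs to $\cS_1$ or $\cS_2$. Also, $\Psi$ commutes with $\1_{\cS_2}$. Therefore
\[
|\ip{\Psi\varphi}\psi|\le\tau\|\1_{\cS_2}\varphi\|\|\1_{\cS_2}\psi\|+\tau\Gamma\|\1_{\cS_1}\psi\| .
\]
We have $\cS_2^+\subset\cU_b$, and Lemma \ref{lem:agmon} applied to $\varphi$ gives
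\[
\|\1_{\cS_2}\varphi\|\le C\|\1_{\cU_b}\varphi\|+Ce^{-r/10}\Gamma .
\]
Together with \eqref{eq:family}, \eqref{eq:wide2} and $\Gamma=e^{\sqrt r}$, this yields
\[
|\ip{\Psi\varphi}\psi|\le Cr^\nu\tau\max_{\cU_b}|\varphi|\max_{\cU_b}|\psi|+e^{-cr}\cM .
\]
The terms that are left all contain $b'$ and are estimated in the same way. This proves \eqref{eq:link}.

\smallskip
\textbf{Step 4: crossing a barrier.} By (c), there is a barrier in each of the intervals $[x-\ell/5,x-\ell/10]$ and $[x+\ell/10,x+\ell/5]$. Let $b_i$ be one of them. For $|j-i|\le r+1$ the bond $b_j$ lies in $[x-\ell/4,x+\ell/4]$, and $a_j:=\max_{\cU_{b_j}}|\psi|\le\cM$. For $|j-i|\le r$ the index $j$ is closed, so \eqref{eq:link} with $I=I_j$ gives
\[
a_j\le Cr^\nu\tau^{1/2}\max(a_{j-1},a_{j+1})+e^{-cr}\cM .
\]
By \eqref{eq:delta}, $Cr^\nu\tau^{1/2}\le1/2$. Iterating $r$ times, we get $a_i\le(2^{-r}+2e^{-cr})\cM$.

Both barriers have $|J_b|\le\tau$, and $T$ lies between them. We apply \eqref{eq:link} to the interval that they cut out, with $U=T$ and $\|\varphi\|\le\Gamma$. This proves \eqref{eq:claim}.

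\smallskip
\textbf{Step 5: conclusion.} Take $m=cr/\ell$, with $c$ from \eqref{eq:claim}. Then $m\le m_0$, and \eqref{eq:claim} implies \eqref{eq:good}. So every $j\in[3,L/\ell-2]$ is good. Since $L^C\Gamma^2e^{-m\ell}\le e^{-1}$, Lemma \ref{lem:shell} gives $\|\1_{\rho_S\ge R}\psi\|\le\Gamma e^{5-R/\ell}$ for $0\le R\le L$. Hence
\[
g_{1/\ell}(S,L,\lambda)\le e^5(L+1)\Gamma\le e^{L^{3/4}} .
\]
The lemma follows because $1/\ell\ge L^{-1/10}$.
\end{proof}

\begin{theorem}\label{thm:chain}
Let $d=1$ and $|\gamma|\le\gamma_0$, and assume \eqref{eq:weak}. Then for every $E\in\N$ there are $m,\zeta,L_0>0$ such that \eqref{eq:G} holds.
\end{theorem}

\begin{proof}
We show that, for $E'=0,\frac12,\dots,E+1$, there are $m\in(0,1/2]$ and $\zeta>0$ with $p(L,E',m)\le e^{-L^\zeta}$ for all large $L$. For $E'=0$ this is \eqref{eq:base}.

Suppose it holds at $E'-\frac12$ with $m_0$ and $\zeta_0$, and let $\zeta_1$ be given by Lemma \ref{lem:restart}. Put $\zeta=\min(\zeta_0/3,\zeta_1,1/8)$ and $m=L_0^{-1/5}$, with $L_0$ large. Then $m\le m_0$, and $m\le L^{-1/10}$ for $L<L_0^2$. Both hypotheses of Lemma \ref{lem:msa} hold, and it gives the claim at $E'$.
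\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
By Theorems \ref{thm:chain} and \ref{thm:loc}, statements (i) and (ii) hold for every $E$. Letting $E$ run through $\N$, we see that $H$ has pure point spectrum almost surely. Every orbit $\{e^{-itH}A\Omega:t\in\R\}$ is then precompact. Since $\Pi_R\to1$ strongly,
\[
\lim_{R\to\infty}\sup_{t\in\R}\|(1-\Pi_R)e^{-itH}A\Omega\|=0,
\]
and \eqref{eq:nospread} follows from \eqref{eq:back}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Mathematical Notes 29, Princeton University Press, 1982.

\bibitem{AENSS} M. Aizenman, A. Elgart, S. Naboko, J. Schenker and G. Stolz, \emph{Moment analysis for localization in random Schr\"odinger operators}, Invent. Math. 163 (2006), 343--413.

\bibitem{AM} M. Aizenman and S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993), 245--278.

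\bibitem{AW} M. Aizenman and S. Warzel, \emph{Localization bounds for multiparticle systems}, Comm. Math. Phys. 290 (2009), 903--934.

\bibitem{An} P. W. Anderson, \emph{Absence of diffusion in certain random lattices}, Phys. Rev. 109 (1958), 1492--1505.

\bibitem{ADFJM} D. N. Arnold, G. David, M. Filoche, D. Jerison and S. Mayboroda, \emph{Localization of eigenfunctions via an effective potential}, Comm. Partial Differential Equations 44 (2019), 1186--1216.

\bibitem{BLG} S. Balasubramanian, Y. Liao and V. Galitski, \emph{Many-body localization landscape}, Phys. Rev. B 101 (2020), 014201.

\bibitem{BAA} D. M. Basko, I. L. Aleiner and B. L. Altshuler, \emph{Metal-insulator transition in a weakly interacting many-electron system with localized single-particle states}, Ann. Physics 321 (2006), 1126--1205.

\bibitem{BW} V. Beaud and S. Warzel, \emph{Low-energy Fock-space localization for attractive hard-core particles in disorder}, Ann. Henri Poincar\'e 18 (2017), 3143--3166.

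\bibitem{BE} P. Borwein and T. Erd\'elyi, \emph{Polynomials and polynomial inequalities}, Springer, 1995.

\bibitem{Ch} V. Chulaevsky, \emph{From fixed-energy localization analysis to dynamical localization: an elementary path}, J. Stat. Phys. 154 (2014), 1391--1429.

\bibitem{CS} V. Chulaevsky and Y. Suhov, \emph{Multi-particle Anderson localisation: induction on the number of particles}, Math. Phys. Anal. Geom. 12 (2009), 117--139.

\bibitem{DGHP} W. De Roeck, L. Giacomin, F. Huveneers and O. Pro\'sniak, \emph{Absence of normal heat conduction in strongly disordered interacting quantum chains}, arXiv:2408.04338.

\bibitem{DS} W. De Roeck and M. Sch\"utz, \emph{An exponentially local spectral flow for possibly non-self-adjoint perturbations of non-interacting quantum spins, inspired by KAM theory}, Lett. Math. Phys. 107 (2017), 505--532; arXiv:1512.07612.

\bibitem{DK} H. von Dreifus and A. Klein, \emph{A new proof of localization in the Anderson tight binding model}, Comm. Math. Phys. 124 (1989), 285--299.

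\bibitem{EK1} A. Elgart and A. Klein, \emph{Localization in the random XXZ quantum spin chain}, Forum Math. Sigma 12 (2024).

\bibitem{EK2} A. Elgart and A. Klein, \emph{Localization phenomena in the random XXZ spin chain}, preprint.

\bibitem{EK3} A. Elgart and A. Klein, \emph{Many-body localization for the random XXZ spin chain in fixed energy intervals}, arXiv:2602.01441.

\bibitem{EKS} A. Elgart, A. Klein and G. Stolz, \emph{Many-body localization in the droplet spectrum of the random XXZ quantum spin chain}, J. Funct. Anal. 275 (2018), 211--258.

\bibitem{ETV} A. Elgart, M. Tautenhahn and I. Veseli\'c, \emph{Anderson localization for a class of models with a sign-indefinite single-site potential via fractional moment method}, Ann. Henri Poincar\'e 12 (2011), 1571--1599.

\bibitem{FM} M. Filoche and S. Mayboroda, \emph{Universal mechanism for Anderson and weak localization}, Proc. Natl. Acad. Sci. USA 109 (2012), 14761--14766.

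\bibitem{FA} L. Fleishman and P. W. Anderson, \emph{Interactions and the Anderson transition}, Phys. Rev. B 21 (1980), 2366--2377.

\bibitem{FS} J. Fr\"ohlich and T. Spencer, \emph{Absence of diffusion in the Anderson tight binding model for large disorder or low energy}, Comm. Math. Phys. 88 (1983), 151--184.

\bibitem{HSS} E. Hamza, R. Sims and G. Stolz, \emph{Dynamical localization in disordered quantum spin systems}, Comm. Math. Phys. 315 (2012), 215--239.

\bibitem{Im} J. Z. Imbrie, \emph{On many-body localization for quantum spin chains}, J. Stat. Phys. 163 (2016), 998--1048.

\bibitem{KN} A. Klein and S. T. Nguyen, \emph{The bootstrap multiscale analysis for the multi-particle Anderson model}, J. Stat. Phys. 151 (2013), 938--973.

\bibitem{MS} R. Mavi and J. Schenker, \emph{Localization in the disordered Holstein model}, Comm. Math. Phys. 364 (2018), 719--764.

\bibitem{NSY} B. Nachtergaele, R. Sims and A. Young, \emph{Quasi-locality bounds for quantum lattice systems. I. Lieb--Robinson bounds, quasi-local maps, and spectral flow automorphisms}, J. Math. Phys. 60 (2019), 061101.

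\bibitem{SS} B. Simon and T. Spencer, \emph{Trace class perturbations and the absence of absolutely continuous spectra}, Comm. Math. Phys. 125 (1989), 113--125.

\bibitem{WZ} W. Wang and S. Zhang, \emph{The exponential decay of eigenfunctions for tight binding Hamiltonians via landscape and dual landscape functions}, Ann. Henri Poincar\'e 22 (2021); arXiv:2003.07987.

\bibitem{Ya} D. A. Yarotsky, \emph{Perturbations of ground states in weakly interacting quantum spin systems}, J. Math. Phys. 45 (2004), 2134--2152.

\end{thebibliography}
\end{document}
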